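\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\mO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathrm H}
\newcommand{\tH}{\widetilde{\mathrm H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
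\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\rank}{rank}

\title{The codimension bound of Calegari--Emerton for the completed cohomology of $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $p\equiv\pm3\pmod 8$ be a prime. We show that the $p$-adic completed homology of $\SL_n(\Z)$, of $\SL_n(\Z[i])$ and of $E_6(\Z)$ has codimension at most the defect $l_0$ over the Iwasawa algebra, for every $n$. This is one of the two inequalities in the codimension formula conjectured by Calegari and Emerton. It implies that mod $p$ homology grows in the congruence tower at least at the predicted rate. The proof uses no Galois representations. It rests on a general fact: if completed homology has codimension $c$, then $2^c$ divides the Lefschetz number of an involution.
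\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and let $G$ be a simply connected semisimple group over $\Q$ of dimension $d$, with a fixed integral model. Let $\Gamma(p^k)\subset G(\Z)$ be the principal congruence subgroups. The completed homology groups
\[
\tH_i:=\varprojlim_k \HH_i(\Gamma(p^k),\Z_p)
\]
are finitely generated modules over the Iwasawa algebra $\Lambda$ of a compact open subgroup of $G(\Q_p)$. After inverting $p$ they are dual to Emerton's completed cohomology. Their size is measured by their \emph{codimension} over $\Lambda[1/p]$, which is $d$ minus the Gelfand--Kirillov dimension of the dual Banach representation.

Let $K_\infty\subset G(\R)$ be a maximal compact subgroup. Put $l_0=\rank G(\R)-\rank K_\infty$ (absolute ranks), and define $q_0$ by $\dim G(\R)/K_\infty=2q_0+l_0$. If $l_0=0$, completed homology has positive rank over $\Lambda$, and much of its study goes through the density of classical automorphic forms. If $l_0>0$, it is a torsion module \cite{CE09}. For $\GL_n$ over CM fields, Ivan\v{c}i\'c and McDonald \cite{IM26} recently worked around this obstacle to prove cases of the conjecture of Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{DPS25} on infinitesimal characters. By \cite{DPS23}, this bounds the size of Hecke eigenspaces from \emph{above}. Here we ask for a bound from \emph{below}: when $l_0>0$, how much completed cohomology is there? The expected answer is the following, which we state with $p$ inverted.

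\begin{conjecture}[{Calegari--Emerton \cite[Conjecture 1.5]{CE12}}]\label{conj}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\tH_i[1/p]=0$ for $i>q_0$.
\item $\tH_{q_0}$ has codimension $l_0$, and $\tH_i$ has codimension greater than $l_0+q_0-i$ for $i<q_0$.
\end{enumerate}
\end{conjecture}

In particular, the number
\[
c(G,p):=\min_i\ \codim \tH_i
\]
should equal $l_0$. The inequality $c(G,p)\ge l_0$ is a non-abelian form of Leopoldt's conjecture. The inequality $c(G,p)\le l_0$ is an existence statement: there should be as many $p$-adic automorphic forms as Galois deformation theory predicts. We prove the second inequality for the groups in the table below. There $E_6$ is the split simply connected group, $V$ is the standard lattice, and $\nu$ is the least dimension of the unipotent radical of a proper parabolic $\Q$-subgroup.
\[
\begin{array}{l|c|c|c|c|c}
G(\Z) & d & l_0 & q_0 & \nu & V\\ \hline
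\SL_n(\Z),\ n\ge3 & n^2-1 & \lfloor (n-1)/2\rfloor & \lfloor n^2/4\rfloor & n-1 & \Z^n\\
\SL_n(\Z[i]),\ n\ge 2 & 2(n^2-1) & n-1 & n(n-1)/2 & 2(n-1) & \Z[i]^n\\
E_6(\Z) & 78 & 2 & 20 & 16 & \Z^{27}
\end{array}
\]

\begin{theorem}[Theorem \ref{thm:main2}]\label{thm:main}
Let $G$ be one of the groups in the table and let $p\equiv\pm3\pmod 8$. Then
\[
\codim \tH_i\le l_0\qquad\text{for some } i\ge q_0 .
\]
If moreover the vanishing statement (a) of Conjecture \ref{conj} holds, then $\tH_{q_0}$ has codimension exactly $l_0$, and every other $\tH_i$ has larger codimension.
\end{theorem}

At finite level this has the following consequence.

\begin{corollary}[Corollary \ref{cor:growth2}]\label{cor:growth}
Let $G$ and $p$ be as in Theorem \ref{thm:main}, and put $N_k=[G(\Z):\Gamma(p^k)]$. As $k\to\infty$, both
\[
\sum_i\dim\HH_i(\Gamma(p^k),\F_p)
\qquad\text{and}\qquad
\sum_i\dim_{\F_p}\HH_i(\Gamma(p^k),V)[p]
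\]
are $\gg N_k^{\,1-l_0/d}$.
\end{corollary}

For $\SL_n(\Z)$ the exponent is greater than $1-\frac1{2n}$. When $l_0\ge2$, Bergeron and Venkatesh \cite{BV13} expect the logarithm of the order of the torsion to be $o(N_k)$. The corollary shows that it is nevertheless close to linear.

\begin{remark}
By transfer, $\tH_i[1/p]$ is a quotient of the corresponding module for any subgroup of finite index in $G(\Z)$. The inequality in Theorem \ref{thm:main} therefore holds at every tame level. The completed homology of $\GL_n$ over $\Q(i)$ at tame level one is a sum of modules induced from that of $\SL_n$, and induction preserves codimension. For $p\equiv5\pmod 8$ the inequality thus applies to the groups studied in \cite{IM26}, with $F=\Q(i)$.
\end{remark}

For other primes and other fields our bound is not sharp, but it is still far smaller than $d$, which grows like $n^2$.

\begin{theorem}[Theorems \ref{thm:main2} and \ref{thm:CM}]\label{thm:other}
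Let $p$ be any odd prime.
\begin{enumerate}[label=(\arabic*)]
\item For $\SL_n(\Z)$ we have $c(G,p)\le (v_2(p^2-1)-2)\lfloor n/2\rfloor$.
\item Let $F$ be an imaginary CM field in which $p$ is unramified, and suppose that $F/F^+$ is unramified above $2$. For $\SL_n(\mO_F)$ we have $c(G,p)\ll_{F,p} n\log n$.
\end{enumerate}
\end{theorem}

Most earlier work on Conjecture \ref{conj} concerns Shimura varieties, where $l_0=0$; see Scholze \cite{Sch15} and Hansen--Johansson \cite{HJ23}. For $l_0>0$, Calegari and Emerton \cite{CE09} proved $c(G,p)\ge1$, and some groups with a symmetric space of small dimension, such as Bianchi groups, can be treated by Poincar\'e duality \cite{CE12}. In general, the standard route to $c(G,p)\le l_0$ is conditional. It assumes that cohomology localized at a non-Eisenstein maximal ideal vanishes outside $[q_0,q_0+l_0]$; see \cite{CG18,GN22}.

Unconditional lower bounds for cohomology have long been obtained from Lefschetz numbers of automorphisms of finite order, notably by Rohlfs \cite{Ro81} and Rohlfs--Speh \cite{RS89}. Kionke \cite{Ki14a,Ki14b} has used Smith theory and Lefschetz numbers to bound growth in congruence towers. These arguments give growth of order $N_k^{\dim H/d}$, where $H$ is the fixed group. For $\SL_n(\Z)$ this exponent is about $\frac12$. We use the same Lefschetz numbers, but we use their $2$-adic valuation in place of their size.

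\subsection{On the method of proof}

Suppose that an involution $\theta$ acts linearly on a vector space, and let $W$ be a stable subspace of codimension $c$. The Koszul resolution of the structure sheaf of $W$ has $\theta$-twisted Euler characteristic $\det(1-\theta)$, the determinant being taken on the conormal space. This is $0$ or $2^c$. Any Iwasawa module with an involution degenerates to a successive extension of such structure sheaves, and the twisted Euler characteristic does not change in the process. This leads to the following statement.

\begin{theorem}[Theorem \ref{thm:div}]\label{thm:divintro}
Let $\theta$ be an involution of $G$ defined over $\Z$. Then $2^{c(G,p)}$ divides the Lefschetz number of $\theta$ on $\HH_*(\Gamma(p),\Q)$.
\end{theorem}

We apply this to an outer involution. Up to an elementary factor, the Lefschetz number is then a product of terms such as $(p^j-1)\zeta(1-j)$, one for each degree $j$ of the fixed group. It is very large. But by the theorem of von Staudt and Clausen, the denominator of $\zeta(1-j)$ cancels almost all of the power of $2$ in $p^j-1$. If $p\equiv\pm3\pmod 8$, each term is divisible by $2$ exactly once. The total valuation comes out to be exactly $l_0$, except for $\SL_{2m}(\Z)$, where it is $l_0+1$. Poincar\'e duality accounts for this last factor of $2$.

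The commutative algebra in this argument has precedents. Avramov and Buchweitz \cite{AB93} bound Betti numbers of graded modules by evaluating the numerator of the Hilbert series at roots of unity. Walker \cite{Wa17} uses an involution to produce the factor $2^c$ in his proof of the total rank conjecture. They deduce large Betti numbers from a large codimension, whereas we deduce a small codimension from a known trace.

\begin{remark}\label{rem:limits}
Let us be clear about what is not proved.
\begin{enumerate}[label=(\arabic*)]
\item We do not prove all of Conjecture \ref{conj}. The method says nothing about the vanishing statement (a), or about the inequality $c(G,p)\ge l_0$.
\item The condition $p\equiv\pm3\pmod 8$ and the choice of the fields $\Q$ and $\Q(i)$ serve only to make the Lefschetz number $2$-adically as small as possible. Without them we obtain the weaker Theorem \ref{thm:other}.
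\item We do not identify a maximal ideal of the Hecke algebra at which the large part of completed homology is supported. That part does not come from the boundary, whose contribution has codimension at least $\nu>l_0$.
\end{enumerate}
\end{remark}

\subsection{Overview of sections}

Section \ref{sec:setup} introduces Iwasawa modules with an involution and their Lefschetz numbers, and recalls what we need about completed homology. Section \ref{sec:div} proves Theorem \ref{thm:divintro} and its refinement by duality. Section \ref{sec:lef} computes the Lefschetz numbers from classical mass formulas. Section \ref{sec:proof} takes their $2$-adic valuations and deduces the results above.

\subsection{Notations and conventions}

The prime $p$ is always odd, and $v_2$ is the $2$-adic valuation with $v_2(2)=1$. For an arithmetic group $\Delta$, we write $\chi(\Delta)\in\Q$ for its orbifold Euler characteristic. Thus $\chi(\Delta')=[\Delta:\Delta']\chi(\Delta)$ for $\Delta'$ of finite index, and $\chi(\Delta)=1/|\Delta|$ if $\Delta$ is finite.

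If $F$ is an imaginary CM field, $F^+$ is its maximal totally real subfield and $\eta$ is the quadratic character of $F/F^+$. The symbol $L(s,\eta^j)$ means $L(s,\eta)$ for odd $j$ and $\zeta_{F^+}(s)$ for even $j$.

\section{Setup}\label{sec:setup}

\subsection{Iwasawa modules with an involution}

Let $K$ be a uniform pro-$p$ group of dimension $d$, with an automorphism $\theta$ such that $\theta^2=1$. Put $\Lambda=\Z_p[[K]]$ and $\Omega=\F_p[[K]]$. These are Noetherian local rings of finite global dimension. Let $\mathfrak m$ be the maximal ideal of $\Omega$. The associated graded ring for the $\mathfrak m$-adic filtration is a polynomial ring \cite[Theorem 7.24]{DDMS}:
\[
S:=\gr\Omega=\F_p[x_1,\dots,x_d].
\]
As $p$ is odd, we may choose the variables so that $\theta x_j=\eps_jx_j$ with $\eps_j=\pm1$.

The \emph{dimension} $\delta(N)$ of a finitely generated $\Omega$-module $N$ is the Krull dimension of the $S$-module $\gr N$. Let $M$ be a finitely generated $\Lambda$-module, and let $M_{\rm tf}$ be its maximal $p$-torsion-free quotient. We put
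\[
\codim M:=d-\delta(M_{\rm tf}/p),
\]
and $\codim M=\infty$ if $M_{\rm tf}=0$. Write $E^a(M)=\Ext^a_\Lambda(M,\Lambda)$, viewed as a left module through $g\mapsto g^{-1}$. We use the following standard facts; see \cite[Theorem 3.3]{AW13}.
\begin{itemize}
\item $\codim M$ is the least $a$ such that $E^a(M)[1/p]\ne0$.
\item $\codim E^a(M)\ge a$, with equality for $a=\codim M$.
\item In a short exact sequence, the codimension of the middle term is the minimum of the other two.
\end{itemize}

\begin{definition}
A \emph{$\theta$-module} is a finitely generated $\Lambda$-module $M$ with a $\theta$-semilinear involution. Its \emph{Lefschetz number} is
\[
\ell(M):=\sum_j(-1)^j\tr\bigl(\theta\mid \Tor_j^\Lambda(\Z_p,M)[1/p]\bigr)\in\Z .
\]
\end{definition}

The function $\ell$ is additive in short exact sequences and vanishes on $p$-power torsion modules. Let $\Lambda_\pm$ denote $\Lambda$ with the involution $\pm\theta$, so that $\ell(\Lambda_\pm)=\pm1$.

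\begin{lemma}\label{lem:res}
Every $\theta$-module $M$ has a finite resolution by finite direct sums of copies of $\Lambda_+$ and $\Lambda_-$. Moreover,
\[
\ell(M)=\sum_a(-1)^a\,\ell(E^a(M)).
\]
\end{lemma}

\begin{proof}
A $\theta$-module is generated by eigenvectors, so it is a quotient of such a sum. Iterating, we reach a syzygy that is free over $\Lambda$. Lift an eigenbasis of its reduction modulo the maximal ideal to eigenvectors. By Nakayama's lemma these form a basis, so the syzygy is again such a sum.

Let $P_\bullet$ be the resulting resolution. We have $\Hom_\Lambda(\Lambda_\pm,\Lambda)\cong\Lambda_\pm$, and $\Hom_\Lambda(P_\bullet,\Lambda)$ has cohomology $E^a(M)$. By additivity, both sides of the formula equal $\sum_j(-1)^j\ell(P_j)$.
\end{proof}

\subsection{Completed homology and the boundary}\label{ssec:completed}

Let $G$ be a smooth affine group scheme over $\Z$ whose generic fibre is simply connected and semisimple, with no $\Q$-simple factor that is compact at infinity. Let $\theta$ be an automorphism of $G$ with $\theta^2=1$. Put
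\[
\Gamma=\Gamma(p),\qquad K_k=\ker\bigl(G(\Z_p)\to G(\Z/p^k)\bigr),\qquad K=K_1.
\]
The group $K$ is uniform, $K_k=K^{p^{k-1}}$, and $\Gamma$ is torsion-free. By strong approximation, $G(\Z)$ is dense in $G(\Z_p)$.

Let $\overline X$ be the Borel--Serre bordification \cite{BS73} of the symmetric space of $G(\R)$. It has dimension $D=2q_0+l_0$. The group $\Gamma\rtimes\langle\theta\rangle$ acts on it, and $\Gamma\backslash\overline X$ is a compact manifold with corners. It is orientable because $G(\R)$ is connected. Taking homology with coefficients in the local system $\Lambda$ gives $\theta$-modules
\[
\tH_i=\HH_i(\Gamma\backslash\overline X,\Lambda),\qquad
\tH_i^\partial=\HH_i(\Gamma\backslash\partial\overline X,\Lambda),\qquad
\tH_i^{\rm BM}=\HH_i(\Gamma\backslash\overline X,\Gamma\backslash\partial\overline X;\Lambda),
\]
which are linked by the long exact sequence of the pair. The first of them is the module of the introduction. There are spectral sequences \cite[\S1]{CE12}
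\begin{align}
\Tor_j^\Lambda(\Z_p,\tH_i)&\Longrightarrow \HH_{i+j}(\Gamma,\Z_p),\label{eq:HS}\\
E^a(\tH_i)&\Longrightarrow \tH^{\rm BM}_{D-a-i}.\label{eq:PD}
\end{align}
The first is $\theta$-equivariant. The second comes from cap product with the fundamental class, so it is equivariant up to the sign by which $\theta$ acts on the orientation. Put
\[
\Lef(\theta):=\sum_i(-1)^i\tr\bigl(\theta\mid\HH_i(\Gamma,\Q)\bigr).
\]
Then \eqref{eq:HS} gives
\begin{equation}\label{eq:lefsum}
\Lef(\theta)=\sum_i(-1)^i\,\ell(\tH_i).
\end{equation}

Recall that $\nu$ is the least dimension of the unipotent radical of a proper parabolic $\Q$-subgroup. We put $\nu=\infty$ if there is none.

\begin{lemma}\label{lem:boundary}
For all $i$ we have $\codim\tH_i^\partial\ge\nu$ and $\delta\bigl(\HH_i(\Gamma\backslash\partial\overline X,\Omega)\bigr)\le d-\nu$.
\end{lemma}

\begin{proof}
The first claim follows from the second, because $\tH^\partial_i/p$ embeds in $\HH_i(\Gamma\backslash\partial\overline X,\Omega)$.

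The boundary is covered by the closed faces attached to maximal parabolic subgroups. Their non-empty intersections are the closed faces attached to proper parabolic subgroups $P$. Each of these is contractible with stabilizer $\Gamma_P=\Gamma\cap P(\Q)$, and they fall into finitely many $\Gamma$-orbits. It therefore suffices to bound the dimension of $\HH_i(\Gamma_P,\Omega)$.

Let $U$ be the unipotent radical of $P$, put $\Gamma_U=\Gamma\cap U(\Q)$, and let $K_U\subset K_P$ be the closures of $\Gamma_U$ and $\Gamma_P$ in $K$. The group $\Gamma_U$ is torsion-free nilpotent of Hirsch length $\dim U=\dim K_U$. Hence $K_U$ is its pro-$p$ completion, and $\HH_*(\Gamma_U,\F_p[[K_U]])$ is $\F_p$ in degree $0$. It follows that
\[
\HH_i(\Gamma_P,\Omega)=\Omega\otimes_{\F_p[[K_P]]}\HH_i\bigl(\Gamma_P/\Gamma_U,\F_p[[K_P/K_U]]\bigr).
\]
The homology group on the right is finitely generated over $\F_p[[K_P/K_U]]$, so it has dimension at most $\dim K_P-\dim U$. Induction adds $d-\dim K_P$ to the dimension.
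\end{proof}

\section{Codimension and divisibility of Lefschetz numbers}\label{sec:div}

In this section we prove Theorem \ref{thm:divintro}. We then use duality to compute the Lefschetz number modulo one more power of $2$.

\subsection{Degeneration to coordinate subspaces}

Let $N=\bigoplus_aN_a$ be a finitely generated graded $S$-module with a compatible involution, and let $N_a^\pm$ be the eigenspaces. Define
\[
P_N(t):=\prod_{j=1}^d(1-\eps_jt)\cdot\sum_a(\dim N_a^+-\dim N_a^-)\,t^a .
\]
This is additive in $N$. If $N$ is free on one generator of degree $a$ and sign $s$, then $P_N(t)=st^a$. By Hilbert's syzygy theorem, $P_N$ is therefore always a Laurent polynomial with integer coefficients.

\begin{lemma}\label{lem:comm}
If $N$ has Krull dimension at most $d-c$, then $2^c$ divides $P_N(1)$.
\end{lemma}

\begin{proof}
Write $N=\Phi/R$, where $\Phi$ is free on a finite set of homogeneous eigenvectors. Fix a monomial order on $\Phi$, and let $N'=\Phi/\operatorname{in}(R)$ be the quotient by the initial submodule. The monomials of $\Phi$ that are not in $\operatorname{in}(R)$ form a basis of both $N$ and $N'$. Every monomial is a homogeneous eigenvector. Hence $P_N=P_{N'}$, and $N$ and $N'$ have the same Krull dimension.

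The module $N'$ is a direct sum of quotients of $S$ by monomial ideals. So it has a finite filtration by monomial submodules whose graded pieces have the form $S/(x_j:j\in J)$, up to a shift of degree and a sign. The bound on the dimension forces $|J|\ge c$. Such a piece contributes
\[
\pm t^a\prod_{j\in J}(1-\eps_jt)
\]
to $P_{N'}(t)$. At $t=1$ this is $0$ or $\pm2^{|J|}$.
\end{proof}

\begin{proposition}\label{prop:div}
If $M$ is a $\theta$-module of codimension at least $c$, then $2^c$ divides $\ell(M)$.
\end{proposition}

\begin{proof}
We may replace $M$ by $M_{\rm tf}$. Put $\overline M=M/p$ and $N=\gr\overline M$. Then $N$ has Krull dimension at most $d-c$. By Lemma \ref{lem:comm}, it is enough to show that $\ell(M)=P_N(1)$.

Consider a finite resolution of $\overline M$ with terms $\Omega_+^{a_j}\oplus\Omega_-^{b_j}$, where $\Omega_\pm=\Lambda_\pm/p$. Tensoring with $\F_p$ and taking eigenspaces gives
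\begin{equation}\label{eq:count}
\sum_j(-1)^j(a_j-b_j)=\sum_j(-1)^j\bigl(\dim\Tor_j^\Omega(\F_p,\overline M)^+-\dim\Tor_j^\Omega(\F_p,\overline M)^-\bigr).
\end{equation}
So the left side does not depend on the resolution. We evaluate it on two resolutions.

First, since $M$ has no $p$-torsion, the resolution of Lemma \ref{lem:res} stays exact modulo $p$. Hence \eqref{eq:count} equals $\ell(M)$.

Second, take a minimal graded free resolution $\Phi_\bullet$ of $N$ whose terms have bases of homogeneous eigenvectors. Lift the images of the basis of $\Phi_0$ to eigenvectors of $\overline M$ in the corresponding steps of the filtration. This gives an equivariant filtered map $Q_0\to\overline M$ that induces $\Phi_0\to N$, where $Q_0$ is a sum of copies of $\Omega_\pm$ with shifted filtrations. By completeness, this map is surjective and strict. Its kernel is complete for the induced filtration and has associated graded module $\ker(\Phi_0\to N)$. Repeating the construction with the kernel, we obtain a finite resolution $Q_\bullet$ of $\overline M$ with $\gr Q_\bullet=\Phi_\bullet$. Hence \eqref{eq:count} equals $\sum_j(-1)^jP_{\Phi_j}(1)=P_N(1)$.
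\end{proof}

\begin{theorem}[Theorem \ref{thm:divintro}]\label{thm:div}
In the setting of Section \ref{ssec:completed}, $2^{c(G,p)}$ divides $\Lef(\theta)$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:div} to each term of \eqref{eq:lefsum}.
\end{proof}

\subsection{A refinement by Poincar\'e duality}

\begin{proposition}\label{prop:dual}
Put $c=c(G,p)$ and suppose that $c<\nu$.
\begin{enumerate}[label=(\arabic*)]
\item $\tH_i$ has codimension $c$ if and only if $\tH_{D-c-i}$ does.
\item If $c\not\equiv l_0\pmod 2$, then $2^{c+1}$ divides $\Lef(\theta)$.
\item If $c\equiv l_0\pmod 2$, then $\Lef(\theta)\equiv\ell(\tH_{(D-c)/2})\pmod{2^{c+1}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work modulo the Serre subcategory of $\theta$-modules of codimension greater than $c$. By Proposition \ref{prop:div}, the function $\ell\bmod 2^{c+1}$ is well defined and additive on the quotient category.

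Every $\tH_i$ has codimension at least $c$. So $E^a(\tH_i)$ is $p$-power torsion for $a<c$, and has codimension greater than $c$ for $a>c$. In the quotient category, only the column $a=c$ of \eqref{eq:PD} survives. The modules $\tH^\partial_j$ also vanish there, by Lemma \ref{lem:boundary}. We obtain isomorphisms in the quotient category, equivariant up to sign:
\[
E^c(\tH_i)\cong\tH^{\rm BM}_{D-c-i}\cong\tH_{D-c-i}.
\]
The module $E^c(\tH_i)$ has codimension $c$ exactly when $\tH_i$ does. This proves (1).

Together with Lemma \ref{lem:res}, the isomorphisms give
\[
\ell(\tH_i)\equiv\pm\,\ell(E^c(\tH_i))\equiv\pm\,\ell(\tH_{D-c-i})\pmod{2^{c+1}}.
\]
These integers are divisible by $2^c$, so signs do not matter modulo $2^{c+1}$. Hence the terms of \eqref{eq:lefsum} with indices $i$ and $D-c-i$ cancel modulo $2^{c+1}$ whenever these indices are distinct. Since $D\equiv l_0\pmod 2$, this proves (2) and (3).
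\end{proof}

\section{Lefschetz numbers of outer involutions}\label{sec:lef}

The computations in this section are of a classical kind; for $\SL_n(\Z)$, compare \cite{Ro81} and \cite{Ki14b}. We give them in detail because we need the exact power of $2$.

\subsection{Reduction to a mass}

We consider four cases. In each of them $G$ acts on a scheme $\B$ of forms with a base point $B_0$, whose stabilizer we call $H$. We write $g^t$ for the transpose.

\begin{enumerate}[label=(\Alph*)]
\item $G=\SL_{2m}$ and $\theta(g)=B_0(g^t)^{-1}B_0^{-1}$, where $B_0$ is the standard alternating matrix. Here $\B$ consists of the alternating matrices with the same Pfaffian as $B_0$, and $H=\Sp_{2m}$.
\item $G=\SL_{2m+1}$ with $m\ge1$, and $\theta(g)=(g^t)^{-1}$. Here $\B$ consists of the symmetric matrices of determinant $1$, $B_0=1$, and $H=\SO_{2m+1}$.
\item $G=\Res_{\mO_F/\Z}\SL_n$, where $F$ is an imaginary CM field in which $p$ is unramified, and $\theta(g)=(\bar g^t)^{-1}$. Here $\B$ consists of the Hermitian matrices of determinant $1$, $B_0=1$, and $H$ is the restriction of scalars of $\SU_n$.
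\item Let $J$ be the split Albert algebra over $\Z$, with its cubic norm and its unimodular trace form. The group $G$ of linear maps preserving the norm is the split simply connected group of type $E_6$; see \cite{GPR23}. We put $\theta(g)=(g^t)^{-1}$, with the transpose taken for the trace form. Here $\B$ consists of the elements of norm $1$, $B_0=1$, and $H$ is the split group $F_4$.
\end{enumerate}

There are finitely many $G(\Z)$-orbits on $\B(\Z)$. Define the \emph{mass}
\[
\mu:=\sum_{B\in G(\Z)\backslash\B(\Z)}\chi\bigl(\operatorname{Stab}_{G(\Z)}(B)\bigr).
\]

\begin{lemma}\label{lem:mass}
In each of the four cases, $\Lef(\theta)=|H(\F_p)|\cdot\mu$.
\end{lemma}

\begin{proof}
Let $Z=\{\gamma\in\Gamma:\gamma\theta(\gamma)=1\}$. The group $\Gamma$ acts on $Z$ by $g\cdot\gamma=g\gamma\theta(g)^{-1}$. Since $\Gamma$ is torsion-free, the components of the fixed set of $\theta$ on $\Gamma\backslash\overline X$ are indexed by $\Gamma\backslash Z$, and the Lefschetz fixed point formula \cite{Ro81,Br82} reads
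\[
\Lef(\theta)=\sum_{\gamma\in\Gamma\backslash Z}\chi\bigl(\operatorname{Stab}_\Gamma(\gamma)\bigr).
\]

We claim that $Z$ is in $\Gamma$-equivariant bijection with $\B_p:=\{B\in\B(\Z):B\equiv B_0\bmod p\}$. In cases (B) and (C) take $B=\gamma$. In case (A) take $B=\gamma B_0$. This matrix is alternating of determinant $1$, and its Pfaffian is determined by the congruence modulo $p$.

In case (D) we use the quadratic representation $x\mapsto U_x$ of $J$. It satisfies $U_x^t=U_x$ and $U_{g\cdot1}=g\theta(g)^{-1}$. It maps $\B_p$ into $Z$. Over $\Q$ it is an immersion of $\B=G/H$ into $G$, because $H=G^\theta$. Let $\gamma\in Z$. As $K$ is pro-$p$ and $p$ is odd, $\gamma=g\theta(g)^{-1}$ for some $g\in K$. Thus $\gamma=U_x$ for an element $x\in\B(\Q)$ with $x\equiv1\bmod p$. Suppose that $x=q^{-a}y$ for a prime $q$, an integer $a>0$ and a primitive $y\in J\otimes\Z_q$. Then $U_y=q^{2a}\gamma\equiv0\bmod q$. This is impossible, since an Albert algebra over a field has no non-zero element $y$ with $U_y=0$. So $x\in\B_p$, and the claim follows.

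Finally, $G(\F_p)=G(\Z)/\Gamma$ acts transitively on $\B(\F_p)$ by Lang's theorem, with stabilizer $H(\F_p)$. Let $\Gamma'\subset G(\Z)$ be the preimage of $H(\F_p)$. Then $\Gamma'\backslash\B_p\to G(\Z)\backslash\B(\Z)$ is a bijection that preserves stabilizers. Passing from $\Gamma'$ to $\Gamma$ multiplies the sum of the Euler characteristics of the stabilizers by $[\Gamma':\Gamma]=|H(\F_p)|$.
\end{proof}

\subsection{The masses}

We use three known formulas.

\begin{enumerate}[label=(M\arabic*)]
\item \emph{Chevalley groups} \cite{Ha71}, \cite[\S3.7]{Ser71}. Let $H$ be split and simply connected, of rank $r$, with degrees $j_1,\dots,j_r$ and Weyl group $W$. Suppose that a maximal compact subgroup of $H(\R)$ has rank $r$, and let $W_c$ be its Weyl group. Then
\[
|\chi(H(\Z))|=\frac{|W|}{2^r|W_c|}\prod_{a=1}^r|\zeta(1-j_a)|.
\]

\item \emph{Odd unimodular lattices.} Let $a+b=2m+1$ with $b=2s$. Put $\epsilon(x)=1$ for $x\equiv\pm1$ and $\epsilon(x)=-1$ for $x\equiv\pm3\pmod8$. The sum of $\chi(\SO(L))$ over the classes of unimodular $\Z$-lattices $L$ of signature $(a,b)$ is
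\[
(-1)^s\binom ms\bigl(1+\epsilon(a-b)2^{-m}\bigr)\prod_{j=1}^m|\zeta(1-2j)|.
\]
This is the Smith--Minkowski--Siegel formula; see \cite[Chapter 16]{CS99} for $b=0$ and \cite{BG05} for arbitrary signature. We have written it for the Euler--Poincar\'e measure \cite[\S3]{Ser71}. The sign is $(-1)^{ab/2}$, and $\binom ms$ is the Euler characteristic of the Grassmannian of $b$-planes in $\R^{2m+1}$.

\item \emph{Gaussian lattices} \cite[\S5]{HK89}. Let $F=\Q(i)$ and put $\Pi_n=2^{-n}\prod_{j=1}^n|L(1-j,\eta^j)|$. Consider positive definite unimodular Hermitian $\Z[i]$-lattices of rank $n$, each weighted by $1/|\mathrm{Aut}|$. The odd ones have total weight $\Pi_n$ if $n$ is odd, and $(2^n-1)\Pi_n$ if $n$ is even. Even ones exist only if $4\mid n$, and then they have total weight $2\Pi_n$.
\end{enumerate}

As a check on the normalizations, (M2) gives $1/24=1/|\SO_3(\Z)|$ in signature $(3,0)$. In signature $(1,2)$ it gives $-1/8$, the Euler characteristic of the reflection group of the $(2,4,\infty)$ triangle. For $n=4$, (M3) gives $1/6144$ and $1/46080$, which are the weights of $\Z[i]^4$ and of the Gaussian $E_8$ lattice.

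In case (C), put $f=[F^+:\Q]$, and let $\mu_0$ be the part of $\mu$ that comes from totally positive definite matrices.

\begin{lemma}\label{lem:herm}
In case (C) we have $\mu=2^{(n-1)f}\mu_0$.
\end{lemma}

\begin{proof}
The $\SL_n(F)$-orbits on $\B(\Q)$ are classified by the numbers $b=(b_\tau)_\tau$ of negative eigenvalues at the real places $\tau$ of $F^+$. These are even, and are otherwise arbitrary in $[0,n]$. Let $H_b$ be the special unitary group of signature $b$. At each finite place there is only one orbit, so the groups $H_b(\A^\infty)$ may all be identified.

By strong approximation for $\SL_n$, the classes of signature $b$ in a given $G(\widehat\Z)$-orbit on $\B(\widehat\Z)$ are indexed by $H_b(\Q)\backslash H_b(\A^\infty)/C$. The compact open subgroup $C$ depends on that orbit but not on $b$. The groups $H_b$ are inner forms of each other and have Tamagawa number $1$. By Hirzebruch proportionality \cite[\S3]{Ser71}, the contribution of signature $b$ to $\mu$ is therefore
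\[
\mu_0\prod_\tau(-1)^{b_\tau(n-b_\tau)}\binom n{b_\tau}.
\]
All the signs are $+1$, and $\sum_{b\text{ even}}\binom nb=2^{n-1}$.
\end{proof}

For $j\ge2$ we abbreviate
\[
z_j:=\begin{cases}
(p^j-1)\,\zeta(1-j)&\text{if $j$ is even},\\
(p^j-\eta_4(p))\,L(1-j,\eta_4)&\text{if $j$ is odd},
\end{cases}
\]
where $\eta_4$ is the quadratic character of $\Q(i)$.

\begin{proposition}\label{prop:lef}
Up to multiplication by an odd integer, $\Lef(\theta)$ equals
\begin{enumerate}[label=(\arabic*)]
\item $z_2z_4\cdots z_{2m}$ for $\SL_{2m}(\Z)$ and for $\SL_{2m+1}(\Z)$;
\item $z_2z_3\cdots z_n$ for $\SL_n(\Z[i])$;
\item $\frac14z_2z_6z_8z_{12}$ for $E_6(\Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:mass}. Up to a power of $p$, the order $|H(\F_p)|$ is the product of the first factors of the $z_j$ listed. It remains to compute $\mu$.

In case (A), $\B(\Z)$ is a single orbit. For $\Sp_{2m}$ we have $|W|/|W_c|=2^m$. So (M1) gives $|\mu|=\prod_{j=1}^m|\zeta(1-2j)|$.

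In case (B), $\GL_{2m+1}(\Z)=\{\pm1\}\times\SL_{2m+1}(\Z)$. So the orbits are the classes of unimodular lattices of signature $(2m+1-2s,2s)$ with $0\le s\le m$. We have $\epsilon(2m+1-4s)=(-1)^s\epsilon(2m+1)$. Hence (M2) gives
\[
\frac{\mu}{\prod_{j=1}^m|\zeta(1-2j)|}
=\sum_{s=0}^m(-1)^s\binom ms+\frac{\epsilon(2m+1)}{2^m}\sum_{s=0}^m\binom ms=\pm1 .
\]

In case (C) with $F=\Q(i)$, every positive definite unimodular lattice is free, with Gram determinant $1$. Also, $\SL_n(\Z[i])$ has index $4$ in $\GL_n(\Z[i])$. So (M3) gives $\mu_0=4u\,\Pi_n$, where $u$ is one of the odd integers $1$, $2^n-1$, $2^n+1$. Since $L(0,\eta_4)=\frac12$, Lemma \ref{lem:herm} gives
\[
\mu=u\prod_{j=2}^n|L(1-j,\eta_4^j)|.
\]

In case (D), $\B(\Z)$ is a single orbit, by Krutelevich's Smith normal form for $J$ \cite{Kr02}. The group $F_4$ has degrees $2,6,8,12$, and $|W|/|W_c|=1152/96=12$. So (M1) gives $|\mu|=\frac34|\zeta(-1)\zeta(-5)\zeta(-7)\zeta(-11)|$.
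\end{proof}

\section{The codimension of completed homology}\label{sec:proof}

We now combine Sections \ref{sec:div} and \ref{sec:lef}. We first prove the main theorem. We then pass to finite level, and finally treat more general CM fields.

\subsection{Conclusion by a $2$-adic calculation}

Put $e=v_2(p^2-1)-2$. Then $e\ge1$, with equality exactly when $p\equiv\pm3\pmod8$.

\begin{lemma}\label{lem:val}
For every $j\ge2$ we have $v_2(z_j)=e$.
\end{lemma}

\begin{proof}
Let $p^*=\eta_4(p)p$. Then $p^*\equiv1\pmod 4$ and $v_2(p^*-1)=e+1$. The first factor of $z_j$ is $\pm((p^*)^j-1)$, which has valuation $e+1+v_2(j)$.

For even $j$ we have $\zeta(1-j)=-B_j/j$, and the Bernoulli number $B_j$ has valuation $-1$ by the theorem of von Staudt and Clausen. For odd $j$ we have $L(1-j,\eta_4)=E_{j-1}/2$, and the Euler number $E_{j-1}$ is odd. In both cases the second factor of $z_j$ has valuation $-1-v_2(j)$.
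\end{proof}

\begin{theorem}[Main theorem \ref{thm:main}]\label{thm:main2}
For every odd prime $p$,
\[
c(G,p)\le
\begin{cases}
e\lfloor n/2\rfloor&\text{for }\SL_n(\Z),\ n\ge3,\\
e(n-1)&\text{for }\SL_n(\Z[i]),\ n\ge2,\\
4e-2&\text{for }E_6(\Z).
\end{cases}
\]
Suppose that $p\equiv\pm3\pmod8$. Then $\codim\tH_i\le l_0$ for some $i\ge q_0$. If in addition $\tH_i[1/p]=0$ for all $i>q_0$, then $\codim\tH_{q_0}=l_0$, and $\codim\tH_i>l_0$ for $i\ne q_0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lef} and Lemma \ref{lem:val}, the three bounds are the values of $v_2(\Lef(\theta))$. So the first assertion follows from Theorem \ref{thm:div}.

Now let $e=1$ and write $c=c(G,p)$. For $\SL_{2m+1}(\Z)$, $\SL_n(\Z[i])$ and $E_6(\Z)$ the bounds are $m$, $n-1$ and $2$. In each case this is $l_0$.

For $\SL_{2m}(\Z)$ with $m\ge2$, the bound is $m=l_0+1$. Suppose that $c=m$. Then $c<2m-1=\nu$, so Proposition \ref{prop:dual}(2) shows that $2^{m+1}$ divides $\Lef(\theta)$. This contradicts $v_2(\Lef(\theta))=m$.

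Thus $c\le l_0<\nu$ in all cases. Let $i$ be any degree with $\codim\tH_i=c$. By Proposition \ref{prop:dual}(1), the degree $i'=D-c-i$ has the same property, and
\[
i+i'=2q_0+(l_0-c)\ge2q_0 .
\]
So one of $i$ and $i'$ is at least $q_0$. If homology vanishes rationally above $q_0$, then both are at most $q_0$. This forces $c=l_0$ and $i=i'=q_0$.
\end{proof}

\begin{remark}
Let $p\equiv\pm3\pmod 8$, and let $G(\Z)$ be $\SL_{2m+1}(\Z)$, $\SL_n(\Z[i])$ or $E_6(\Z)$. Then $v_2(\Lef(\theta))=l_0$. Propositions \ref{prop:dual}(3) and \ref{prop:div} therefore give an unconditional dichotomy: either some $\tH_i$ has codimension less than $l_0$, or $\tH_{q_0}$ has codimension exactly $l_0$.
\end{remark}

\subsection{Growth of homology at finite level}

\begin{lemma}\label{lem:HK}
Let $M$ be a non-zero finitely generated $\Omega$-module of dimension $\delta$. As $k\to\infty$,
\[
\dim\HH_0(K_k,M)\gg p^{k\delta}
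\qquad\text{and}\qquad
\dim\HH_j(K_k,M)\ll p^{k\delta}\quad\text{for all }j.
\]
\end{lemma}

\begin{proof}
Put $q=p^{k-1}$, and let $I$ be the kernel of $\Omega\to\F_p[K/K_k]$. Then $\HH_j(K_k,M)=\Tor_j^\Omega(\Omega/I,M)$. The ideal $I$ is generated by the elements $g^q-1=(g-1)^q$, so $I\subset\mathfrak m^q$. Hence $M/IM$ surjects onto $M/\mathfrak m^qM$. This gives the first estimate.

We have $\gr(\Omega/I)=S/(x_1^q,\dots,x_d^q)$, since the right side surjects onto the left and both have dimension $q^d$. Using a filtered free resolution of $M$, as in the proof of Proposition \ref{prop:div}, we get
\[
\dim\Tor_j^\Omega(\Omega/I,M)\le\dim\Tor_j^S\bigl(S/(x_1^q,\dots,x_d^q),\gr M\bigr).
\]
The right side is the length of the $j$-th Koszul homology of $x_1^q,\dots,x_d^q$ on $\gr M$. For a module of Krull dimension $\delta$, this length is $O(q^\delta)$ by \cite[Proposition 1]{Sei89}.
\end{proof}

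\begin{corollary}[Corollary \ref{cor:growth}]\label{cor:growth2}
Let $G$ and $V$ be as in the table, and let $p\equiv\pm3\pmod8$. Then
\[
\sum_i\dim\HH_i(\Gamma(p^k),\F_p)\gg p^{k(d-l_0)}
\qquad\text{and}\qquad
\sum_i\dim_{\F_p}\HH_i(\Gamma(p^k),V)[p]\gg p^{k(d-l_0)}.
\]
\end{corollary}

\begin{proof}
Put $M_i=\HH_i(\Gamma,\Omega)$ and $\delta=\max_i\delta(M_i)$. Since $\tH_i/p$ embeds in $M_i$, Theorem \ref{thm:main2} gives $\delta\ge d-l_0$. Let $i$ be the least degree with $\delta(M_i)=\delta$. Consider the spectral sequence
\[
\HH_j(K_k,M_{i'})\Longrightarrow\HH_{i'+j}(\Gamma(p^k),\F_p).
\]
No differential leaves $\HH_0(K_k,M_i)$, and those that enter it come from terms with $i'<i$. By Lemma \ref{lem:HK}, these terms have dimension $O(p^{k(\delta-1)})$. Hence $\dim\HH_i(\Gamma(p^k),\F_p)\gg p^{k\delta}$, which proves the first estimate.

Let $b_k$ be the total rank of $\HH_*(\Gamma(p^k),V)$, and let $t_k$ be the total dimension of its $p$-torsion. The group $\Gamma(p^k)$ acts trivially on $V/p$. So the universal coefficient sequence and the first estimate give
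\[
b_k+2t_k\gg p^{k(d-l_0)}.
\]
No irreducible constituent of $V\otimes_\Z\C$ is isomorphic to its twist by the Cartan involution. Unitary representations therefore have no relative Lie algebra cohomology with coefficients in $V$ or its dual \cite[II.6.12]{BW00}, and so interior cohomology vanishes. Thus $b_k$ is at most the total rank of the homology of the boundary with coefficients in $V$. This is at most the corresponding dimension for $V/p$, which is $O(p^{k(d-\nu)})$ by Lemmas \ref{lem:boundary} and \ref{lem:HK}. Since $\nu>l_0$, the second estimate follows.
\end{proof}

\subsection{More general CM fields}

\begin{theorem}\label{thm:CM}
Let $F$ be an imaginary CM field such that $F/F^+$ is unramified above $2$. Let $p$ be an odd prime that is unramified in $F$. For $G=\Res_{\mO_F/\Z}\SL_n$ with $n\ge2$, we have $c(G,p)\ll_{F,p}n\log n$.
\end{theorem}

\begin{proof}
All implied constants depend only on $F$ and $p$. For $j\ge2$ put $a_j=L(1-j,\eta^j)$, a non-zero rational number.

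At each finite place, the extension $F/F^+$ is at most tamely ramified. So the integral Hermitian matrices of determinant $1$ form a single local orbit \cite{Ja62}. The stabilizer is a parahoric subgroup, and it is hyperspecial away from the ramified places. The mass formula \cite[Proposition 2.13]{GHY01} gives
\[
\mu_0=2^{-(n-1)f}\prod_{j=2}^n|a_j|\prod_{v\text{ ramified}}\lambda_v .
\]
Here $\lambda_v$ is a power of the odd number $Nv$ times the ratio of the orders of two reductive groups of rank at most $n$ over the residue field at $v$. The order of such a group has $2$-adic valuation $O(n)$, and the same holds for $|H(\F_p)|$. By Lemmas \ref{lem:mass} and \ref{lem:herm} and Theorem \ref{thm:div},
\[
c(G,p)\le\sum_{j=2}^nv_2(a_j)+O(n).
\]

Let $\mathfrak c$ be a prime ideal of $F^+$ that is prime to $2$ and unramified in $F$. Put
\[
a_j^{\mathfrak c}=\bigl(1-\eta(\mathfrak c)^jN\mathfrak c^{\,j}\bigr)a_j .
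\]
By Deligne--Ribet \cite{DR80}, $a_j^{\mathfrak c}$ lies in $\Z[1/N\mathfrak c]$. Applying this to two primes $\mathfrak c$ with coprime norms shows that the denominator of $a_j$ is at most $\exp(O(j))$. The functional equation gives $|a_j|\le\exp(O(j\log j))$. Fixing $\mathfrak c$, we conclude that
\begin{equation}\label{eq:single}
v_2(a_j)\le v_2(a_j^{\mathfrak c})\ll j\log j.
\end{equation}

Now let $j$ run through one parity class. Again by \cite{DR80}, there is a power series $h\in\Z_2[[T]]$ such that $h(5^j-1)$ is $a_j^{\mathfrak c}$ times the Euler factors at the places above $2$. These factors are odd for $j\ge2$. In particular $h\ne0$. By Weierstrass preparation,
\[
v_2(a_j^{\mathfrak c})=w+\sum_\alpha v_2(5^j-1-\alpha),
\]
where $w\ge0$ is a constant and $\alpha$ runs over the finitely many roots of $h$ in the open unit disc, counted with multiplicity.

Fix a root $\alpha$, and let $j_0\le n$ maximize $v_2(5^j-1-\alpha)$. The term $j=j_0$ is $O(n\log n)$ by \eqref{eq:single}. For $j\ne j_0$, the ultrametric inequality gives
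\[
v_2(5^j-1-\alpha)\le v_2(5^j-5^{j_0})=2+v_2(j-j_0),
\]
and the sum of these bounds over $j\le n$ is $O(n)$. Summing over the roots and the two parity classes gives $\sum_{j=2}^nv_2(a_j^{\mathfrak c})\ll n\log n$. The theorem follows.
\end{proof}

\end{document}
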